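# Amenable groups with an indexed word problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finitely generated amenable group has an indexed word problem exactly when it is virtually cyclic. Hence the conjecture that only virtually free groups have an indexed word problem holds for all solvable groups and all groups of intermediate growth. The main step applies to arbitrary groups. If the word problem is indexed, then the random walk with steps in a symmetric set $S$ of elements of length at most $r$ has spectral radius at most $(2r)^C|S|^{-c}$, for constants $C,c>0$. The proof rests on a finite visit property of indexed derivations.

## Introduction

The word problem of a finitely generated group is the language of all words over its generators that evaluate to the identity. At the bottom of the Chomsky hierarchy, this language reflects the algebra of the group precisely. It is regular just for finite groups [Ani71], and context-free just for virtually free groups [MuSc83, Dun85]. The next classical family is that of the indexed languages [Aho68]. No group with an indexed word problem is known apart from the virtually free ones, and it is conjectured that there is none; see [GiSh98] and the open problems of [CEF18].

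In this paper we prove the conjecture for amenable groups. We do not prove it in general.

We first describe the two notions involved. An indexed grammar is a context-free grammar in which each nonterminal carries a stack. A production may push or pop, and a branching production hands a copy of the stack to each branch. Arbitrarily many distant parts of a word can therefore depend on the same unbounded information.

The amenable groups include all solvable groups and all groups of subexponential growth. Examples are the lamplighter group $\mathbb Z_2\wr\mathbb Z$, the Baumslag–Solitar groups $BS(1,n)$, and Grigorchuk's group [Gri84]. We need just one of their properties: a symmetric random walk on an amenable group returns to its origin with a probability that decays subexponentially [Kes59].

Earlier results cover smaller language families or special groups. Gilman and Shapiro [GiSh98] prove the conjecture for accessible groups whose word problem is accepted by a deterministic nested stack automaton with limited erasing. Bishop, Elder, Evetts, Gallot and Levine [BEEGL25] show that a group with a word problem in the subfamily EDT0L is a torsion group. An indexed word problem also makes membership in rational subsets decidable. This excludes $\mathbb Z\wr\mathbb Z$, but not the lamplighter group [LSZ15].

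For $\mathbb Z^2$ the question is equivalent to Marsh's conjecture that the language MIX is not indexed. Its word problem is multiple context-free [Sal15], but not tree-adjoining [KaSa12]. Recently Yuyama [Yuy26] showed that the word problem of $\mathbb Z^3$ is not a well-nested multiple context-free language; these languages form another subfamily of the indexed ones.

Our first step resembles the finite visit argument of Engelfriet and Hoogeboom [EnHo01, Section 6]. They cut a computation of a two-way transducer at a tape position and examine the excursions across the cut. If an input has only finitely many outputs, then a bounded number of these excursions suffices. We cut a derivation at a level of its stack instead. The excursions are now the subtrees that pop below that level, and the role of the finiteness assumption is played by the fact that every derived word has the same value in the group. Again a bounded number of excursions suffices. The resulting surgery is a relative of Gilman's shrinking lemma [Gil96], and like that lemma it uses a well-quasi-order.

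The paper has four sections.

Section 1 fixes notation. In Section 2 we establish the finite visit property and draw two consequences for derivation trees.

Section 3 contains the main step, Theorem 10. A word of value 1 can be shrunk to another such word, and this imposes two successive conditions on a random word where there was only one. Repeating the argument makes the return probability exponentially small, unless the set of steps has polynomial size. An amenable group with an indexed word problem thus has polynomial growth.

Section 4 deals with polynomial growth, where counting no longer helps. By Gromov's theorem only $\mathbb Z^2$ remains to be excluded, and we do so with an explicit word. The results are collected in Theorem 18.

## 1 Preliminaries

**Words.** The empty word is $\lambda$. An *interval* of a word is a set of consecutive positions. A set of positions *splits* an interval if it contains some, but not all, of its positions.

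**Groups.** Let $G$ be a group and $\Sigma$ a finite alphabet with a surjective homomorphism $\Sigma^*\to G$. The image of a word is its *value*, and the *word problem* consists of the words of value 1. The *length* of a group element is the least length of a word with that value.

Indexed languages are closed under inverse homomorphisms [Aho68]. Having an indexed word problem is therefore independent of $\Sigma$, and is inherited by finitely generated subgroups.

**Random walks.** Let $S\subseteq G$ be finite, nonempty and symmetric, that is, $S=S^{-1}$. Let $u_1,u_2,\dots$ be independent uniformly distributed elements of $S$. We write
$$p_n=\Pr[u_1\cdots u_n=1],\qquad \rho(S)=\lim_{n\to\infty}p_{2n}^{1/2n}.$$
The number $\rho(S)\le1$ is the *spectral radius*. The operator $(Pf)(g)=|S|^{-1}\sum_{u\in S}f(gu)$ on $\ell^2(G)$ is self-adjoint.

**Proposition 1** ([Kes59], [Gro81]).

1. *If $S$ is contained in an amenable subgroup of $G$, then $\rho(S)=1$.*
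2. *A finitely generated group of polynomial growth is virtually nilpotent.*

**Indexed grammars.** We use the standard normal form, with four kinds of productions:
$$A\to BC,\qquad A\to Bf,\qquad Af\to B,\qquad A\to a.$$
Here $A,B,C$ are nonterminals, $f$ is an index, and $a\in\Sigma\cup\{\lambda\}$.

A node of a derivation tree has a label $(A,\sigma)$, where the *stack* $\sigma$ is a word of indices, top first. The root has the empty stack. According to the production applied, a node is of one of four kinds.

- A *branching* node $(A,\sigma)$ has children $(B,\sigma)$ and $(C,\sigma)$.
- A *push* node $(A,\sigma)$ has the child $(B,f\sigma)$.
- A *pop* node $(A,f\sigma)$ has the child $(B,\sigma)$.
- A *terminal* node is a leaf that derives $a$.

The *height* of a node is the length of its stack. The positions derived from node $\nu$ form an interval $I(\nu)$. Any two such intervals are nested or disjoint.

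## 2 Finite Visit Derivations

In this section we fix an indexed grammar with $k$ nonterminals, and assume that all words of its language $L$ have value 1 in $G$. We show that the part of a derivation above a given stack level can be replaced by one that crosses this level a bounded number of times.

**Lemma 2.** *Two nodes with the same label derive words of the same value.*

*Proof.* Replace the subtree at the first node by a copy of the subtree at the second. The old and the new tree both derive a word of value 1. Now cancel the common prefix and suffix. ∎

**Scopes.** The *scope* of a node $\nu$ consists of the nodes that can be reached from $\nu$ by a downward path on which the height never falls below that of $\nu$. An *exit* of $\nu$ is a node outside the scope whose parent is inside. All exits of $\nu$ have the same stack, that of $\nu$ without its top, and their intervals are disjoint. A node with empty stack has no exits.

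The *type* of $\nu$ consists of its nonterminal and its top index, if any. The productions in the scope never inspect the rest of the stack of $\nu$. A *frame* of a given type is any partial derivation tree that starts from that type and is expanded until only terminal leaves and exits remain. Thus the scope of $\nu$, together with its exits, is a frame.

A set $E$ of exits of $\nu$ is *sufficient* if some frame of the type of $\nu$ has, for every nonterminal, exactly as many exits as $E$ has. We may then replace the scope of $\nu$ by this frame, attach the subtrees at the members of $E$, and discard the subtrees at the other exits. The result is again a derivation tree. The set of all exits is sufficient.

**Example 3.** Let $G=\mathbb Z$, with letters $a,\bar a$ of values $1,-1$. Allowing productions that are not in normal form, consider
$$Z\to Tg,\quad T\to Tf,\quad T\to A,\quad A\to AA,\quad A\to BC,$$
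$$Bf\to aB,\quad Cf\to\bar aC,\quad Bg\to\lambda,\quad Cg\to\lambda.$$
For $n\ge1$, a node $(A,f^ng)$ that derives $(a^n\bar a^n)^j$ has $2j$ exits. Any two exits with different nonterminals form a sufficient set.

**Lemma 4.** *For every $t\ge1$ there is a number $K(t)>t$ with the following property. Let $E'$ be a sufficient set of exits of a node, and let $F\subseteq E'$ with $|F|\le t$. Then there is a sufficient set $E$ with $F\subseteq E\subseteq E'$ and $|E|<K(t)$, witnessed by a frame with at most $K(t)$ terminal letters.*

*Proof.* Represent a set of exits by the vector in $\mathbb N^k$ that counts its nonterminals. Fix a type and a vector $z$ with sum at most $t$. By Dickson's lemma, among the vectors $\ge z$ that belong to frames of this type, only finitely many are minimal. Fix a frame for each minimal vector.

There are finitely many types and finitely many $z$. So we can choose $K(t)$ larger than $t$ and than the numbers of exits and letters in all these frames.

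Now let $z$ be the vector of $F$. One of the minimal vectors lies between those of $F$ and $E'$. Choose $E$ with that vector. ∎

We take $K(t)$ to be nondecreasing in $t$. A set $E$ and a frame as in the lemma form a *reduct* of $\nu$. The exits in $E$ are *retained*, and
$$R=I(\nu)\setminus\bigcup_{\xi\in E}I(\xi)$$
is the *remainder* of the reduct. It is a union of at most $K(t)$ intervals.

**Markings.** A *marking* selects the nodes whose interval has some property that is inherited by larger intervals. It is *$t$-bounded* if every node has at most $t$ marked exits. Fix a $t$-bounded marking.

The *core* $Q(\nu)$ is $I(\nu)$ minus the intervals of the marked exits of $\nu$. The core of the root is the whole word. By Lemma 4, every node has a reduct that retains all its marked exits. We say that such a reduct *respects* the marking. Its remainder is contained in $Q(\nu)$.

The *successors* of a branching node are its two children. The successors of a push node with child $\mu$ are $\mu$ and the marked exits of $\mu$. Other nodes have none. The *core tree* is obtained from the root by repeatedly taking successors. We record three facts.

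**(a)** A successor of $\nu$ lies in the scope of $\nu$.

**(b)** The core of a branching or push node is the disjoint union of the cores of its successors.

For a branching node this is clear. For a push node $\nu$ with child $\mu$, the exits of $\nu$ are the exits of the exits of $\mu$, and a marked one lies below a marked exit of $\mu$.

**(c)** If two nodes are incomparable in the core tree, then the interval of some node contains one of their cores and is disjoint from the other.

Indeed, they descend from different successors of a common node. At least one of these two successors is a child of a branching node or a marked exit. Its interval is as required.

**Lemma 5.** *Let $\theta\ge2$, and let $\mathcal S$ be a family of at least $\theta$ disjoint nonempty intervals. Assume that the interval of each unmarked node contains fewer than $\theta$ members of $\mathcal S$. Then the core of some node of the core tree contains at least $\theta$ and at most $2t\theta$ members.*

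*Proof.* Take a lowest node $\nu$ of the core tree whose core contains at least $\theta$ members. It is marked and not terminal. It is not a pop node either, since a marked pop node has an empty core. So (b) applies.

There are at most $t+1$ successors, and the core of each contains at most $\theta-1$ members. Any other member in $Q(\nu)$ crosses the border between the two children of a branching node, or an end of a marked exit of the child of a push node. There are at most $2t$ such members. The total is at most $(t+1)(\theta-1)+2t\le2t\theta$. ∎

**Lemma 6.** *Along any downward path $\nu_1,\dots,\nu_n$ of the core tree, one can choose reducts that respect the marking and whose remainders satisfy $R_1\supseteq\dots\supseteq R_n$.*

*Proof.* Choose any respecting reduct for $\nu_n$, and proceed upwards. Suppose that the reduct of $\nu_{i+1}$ retains $E_{i+1}$, and carry out this replacement in the derivation tree.

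By (a), the exits of $\nu_i$ in the new tree are those old exits that are not below $\nu_{i+1}$, or are at or below a member of $E_{i+1}$. They form a sufficient set $E'$. It contains all marked exits of $\nu_i$, because ancestors of marked nodes are marked. Lemma 4 gives a respecting reduct with $E_i\subseteq E'$. No member of $E'$ meets $R_{i+1}$, so $R_i\supseteq R_{i+1}$. ∎

## 3 Grammars and Random Walks

We now assume that $L$ is the entire word problem of $G$, and that $\Sigma$ contains a letter of value 1. We first turn the results of Section 2 into a statement about words. After that, derivation trees are not needed in this section.

A *cut* of a word $w$ consists of:

- an interval $I$;
- fewer than $K$ disjoint subintervals $I_1,I_2,\dots$ of $I$;
- a prescription for concatenating the factors at the $I_i$, each once and in some order, with at most $K$ additional letters.

Substituting this concatenation for the factor at $I$ gives the *reduced word*. An interval is *kept* if it lies outside $I$ or within a single $I_i$. It is *removed* if it lies within $I$ and outside all $I_i$. In a family of disjoint intervals, at most $2K$ members are neither kept nor removed.

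**Lemma 7.** *There are constants $K$ and $D$ with the following property. Let $s\ge1$, let $w\in L$, and let $\mathcal S$ be a family of at least $Ds$ disjoint nonempty intervals of $w$. Then $w$ has a cut whose reduced word is in $L$, and which keeps at least $s$ members and removes at least $s$ members of $\mathcal S$.*

*Proof.* Put $t=K(1)$, $K=K(t)$ and $D=9K^2$. In a derivation tree of $w$, mark the nodes whose interval contains at least $s$ members. Every reduct defines a cut with reduced word in $L$.

Suppose first that some node has more than $t$ marked exits. Apply Lemma 4 with one of them as $F$. Fewer than $K(1)=t$ exits are retained. Hence one marked exit is retained and another is not, and the cut is as required.

Otherwise the marking is $t$-bounded. Lemma 5, with $\theta=3Ks$, gives a node whose core contains between $3Ks$ and $6K^2s$ members. Take a respecting reduct of it.

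Each retained unmarked exit meets at most $s+1$ members. So at least $3Ks-K(s+1)\ge s$ members are removed. At most $6K^2s$ are removed, so at least $Ds-6K^2s-2K\ge s$ are kept. ∎

Let $r\ge1$, and let $S$ be a nonempty symmetric set of elements of length at most $r$. For each of them we fix a word of length exactly $r$.

Repeated cutting produces words in which a few random steps are separated by long fixed factors. We therefore define
$$\pi_j=\sup_{g_0,\dots,g_j\in G}\Pr[g_0u_1g_1\cdots u_jg_j=1].$$
Clearly $p_j\le\pi_j\le1/|S|$ for $j\ge1$.

The next two lemmas bound $\pi$ in terms of $p$, and $p$ in terms of $\pi$. The first holds in every group. It uses the familiar test function argument for lower bounds on return probabilities, cf. [CoGr97].

**Lemma 8.** *For $j\ge1$ and even $n\ge2$ we have $\pi_j^{1/j}\le(|S|^jp_n)^{1/n}$.*

*Proof.* For every $g$, the Cauchy–Schwarz inequality gives
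$$\Pr[u_1\cdots u_n=g]=\langle P^{n/2}\delta_1,P^{n/2}\delta_g\rangle\le p_n.$$
Let $f\ge0$ have $\ell^2$-norm 1 and support of size at most $v$. By Jensen's inequality for the positive operator $P^2$,
$$\|Pf\|^n=\langle P^2f,f\rangle^{n/2}\le\langle P^nf,f\rangle\le p_n\Big(\sum_gf(g)\Big)^2\le vp_n.$$

The distribution of $g_0u_1g_1\cdots u_jg_j$ arises from a point mass by $j$ applications of $P$, alternating with right translations. Translations preserve the norm, and all supports have size at most $|S|^j$. The final distribution therefore has norm at most $(|S|^jp_n)^{j/n}$. This also bounds its value at 1. ∎

**Lemma 9.** *There is a constant $C_1$, independent of $S$ and $r$, with the following property. Let $s\ge K$ and $\gamma\ge0$, and assume that $\pi_j\le e^{-\gamma j}$ for $1\le j\le Ds$. Then, for all $n\ge s$,*
$$-\frac{\log p_n}{n}\ \ge\ \gamma-\frac{2K\gamma+C_1\log(2nr)}{s}.$$

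*Proof.* A *template* is a word in which certain disjoint intervals of length $r$, the *boxes*, are left open. We fill the boxes independently with the words chosen for uniformly distributed elements of $S$.

A word of length at most $nr$ has at most
$$(nr+1)^{2K}(|\Sigma|+K+1)^{2K}\le(2nr)^{C_1}$$
cuts, for a suitable constant $C_1$. Put $B=(2nr)^{C_1}e^{2K\gamma}\ge1$. We claim that a template of length at most $nr$ with $j\ge s$ boxes has value 1 with probability at most
$$e^{-\gamma j}B^{j/s-1}.\tag{1}$$
The template consisting of $n$ boxes then yields the lemma.

We use induction on $j$. For $j<Ds$ the probability is at most $\pi_j$, and (1) holds by assumption.

Let $j\ge Ds$. Whenever the filled template has value 1, Lemma 7 provides a cut that keeps $j_1\ge s$ boxes, removes $j_2\ge s$ boxes, and has a reduced word of value 1. The numbers $j_1,j_2$ depend only on the positions of the cut and of the boxes. They are smaller than $j$, and $j_1+j_2\ge j-2K$.

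Fix such a cut. We estimate the probability that the reduced word and the whole word both have value 1.

First condition on the contents of the boxes that are neither kept nor removed. The reduced word is then a template with $j_1$ boxes. It is no longer than the original, since at least $s\ge K$ letters were removed and at most $K$ added. So (1) applies to it, with $j_1$ in place of $j$.

Next condition also on the contents of the kept boxes. This determines the reduced word, and leaves the whole word as a template with $j_2$ boxes. So (1) applies to it, with $j_2$ in place of $j$.

Multiplying the two estimates and summing over the cuts, we obtain at most
$$(2nr)^{C_1}e^{-\gamma(j_1+j_2)}B^{(j_1+j_2)/s-2}\le(2nr)^{C_1}e^{2K\gamma}e^{-\gamma j}B^{j/s-2}.$$
The right-hand side equals (1). ∎

We now apply the two lemmas alternately, doubling $s$ in each round. The losses turn out to be summable.

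**Theorem 10.** *Let $G$ be a finitely generated group with an indexed word problem. There are constants $C,c>0$ such that, for every $r\ge1$ and every nonempty symmetric set $S$ of elements of length at most $r$,*
$$\rho(S)\le(2r)^C|S|^{-c}.$$

*Proof.* For $i\ge0$ put $s_i=2^i\cdot16K$ and $n_i=16D^2s_i^2$. Define
$$\gamma_0=\frac{\log|S|}{Ds_0},\qquad\gamma_{i+1}=\gamma_i-\frac{\gamma_0}{4\cdot2^i}-\frac{C_1\log(2n_ir)}{s_i}.$$
The sum over $i$ of the last terms is at most $C\log(2r)$, for a constant $C$. Hence all $\gamma_i$ lie between $\gamma_0$ and
$$\gamma=\gamma_0/2-C\log(2r).$$
We show that $\rho(S)\le e^{-\gamma}$, which is the assertion with $c=1/(2Ds_0)$. We may assume that $\gamma>0$.

We claim that $\pi_j\le e^{-\gamma_ij}$ for $1\le j\le Ds_i$. For $i=0$ this follows from $\pi_j\le1/|S|$.

Assume the claim for $i$, and let $j\le Ds_{i+1}=2Ds_i$. By Lemmas 8 and 9, with $n=n_i$,
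$$-\frac{\log\pi_j}{j}\ \ge\ \gamma_i-\frac{2K\gamma_0}{s_i}-\frac{C_1\log(2n_ir)}{s_i}-\frac{2Ds_i\log|S|}{n_i}.$$
The first and the last of the subtracted terms both equal $\gamma_0/(8\cdot2^i)$. So the right-hand side is $\gamma_{i+1}$, which proves the claim.

It follows that $p_j\le\pi_j\le e^{-\gamma j}$ for all $j\ge1$, and thus $\rho(S)\le e^{-\gamma}$. ∎

**Corollary 11.** *Let $G$ have an indexed word problem, and let $H$ be an amenable subgroup. The number of elements of $H$ of length at most $r$ in $G$ is bounded by a polynomial in $r$. If $H$ is finitely generated, it is virtually nilpotent.*

*Proof.* Take $\Sigma$ closed under inverses, and let $S$ be the set of these elements. Proposition 1(1) and Theorem 10 give $|S|\le(2r)^{C/c}$.

If $H$ is finitely generated, its own balls are contained in balls of $G$ of proportional radius. So Proposition 1(2) applies. ∎

## 4 Polynomial Growth

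Corollary 11 leaves the virtually nilpotent groups. These are handled by the following case, which is the statement conjectured by Marsh.

**Theorem 12.** *The word problem of $\mathbb Z^2$ is not indexed.*

We use letters $a,\bar a,b,\bar b$, of values $(1,0),(-1,0),(0,1),(0,-1)$. The first two are *horizontal*, the others *vertical*. The sum of the values at a set $J$ of positions is written $(x(J),y(J))$.

Fix a grammar as in Section 2, and put
$$t=k+2,\qquad K=K(t),\qquad\beta=4tK+1.$$
Carrying out a reduct exchanges its remainder $R$ for at most $K$ letters, without changing the value of the word. Since the group is commutative,
$$|x(R)|\le K,\qquad|y(R)|\le K.\tag{2}$$

We construct a word of value $(0,0)$ that has no derivation. Its vertical parts will force a large binary tree into any derivation, and its horizontal parts will forbid such a tree.

The use of nested oscillations at separated scales, in Lemma 14, follows the lower bounds for one-dimensional walks in [ChVy20, BEEGL25]. Lemma 17 is a version of the usual pebbling argument for binary trees.

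### 4.1 A word without a derivation

The word has the form $w=w_0\,\bar a^{\ell}\,C_0$. Here $C_0$ is a power of $b$ or of $\bar b$, called the *closing column*. The factor $w_0$ is built in three steps, initially with rational exponents.

*Step one: the layout.* Start with one *slot* of depth $t$. As long as there is a slot of depth $d>0$, replace it by
$$C\ \square\square\ C\ \square\square\ \cdots\ \square\square\ C.$$
Each $\square$ is a new slot of depth $d-1$. Each $C$ is a new *column*, and the new columns have alternating *signs*. Their number is one more than the number of columns that exist already, counting $C_0$.

Columns are ordered by age. The oldest is $C_0$, and columns created together are ordered from left to right. Let $m$ be the final number of columns, and put $M=2m+1$.

Each slot of depth 0 becomes a *beam*, which consists of $\beta$ consecutive *segments*. Numbering the segments of all beams from left to right, the $j$-th is $a^{2^ju}$, where for now $u=1$. Let $\ell$ be the total length of the beams.

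*Step two: oscillations.* Each column other than $C_0$ starts as a *cell* of depth $2K$. One at a time, replace each cell of depth $d>0$ by
$$\big((a^{\delta}\,\square)^M\ \bar a^{M\delta}\big)^n,$$
where each $\square$ is a new cell of depth $d-1$, a *child* of the old one. The $n$ factors are the *periods* of the cell, and the letters just introduced are its *own* letters.

The first replacement uses $\delta=u/(20KM)$. Each further replacement, in whatever column, divides $\delta$ by $20KM$. The number of periods is any integer
$$n>m(4W/\delta+2),\tag{3}$$
where $W$ is the total length of the horizontal letters present before this replacement, including $\bar a^\ell$.

When this is finished, multiply all horizontal lengths, and $u$, by a common factor. Choose it so that they become integers and the smallest $\delta$ is at least $10K$. This does not affect (3).

*Step three: vertical letters.* Each cell of depth 0 becomes a *block* of $\beta$ consecutive segments. These consist of letters $b$ in a positive column and of letters $\bar b$ in a negative one.

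Number the vertical segments starting in the youngest column, from left to right within each column. The $j$-th gets length $2^jK$. Thus each exceeds the total length of all earlier ones by more than $K$. Finally, choose $C_0$ so that $w$ has value $(0,0)$. This determines its sign.

We identify slots, columns, cells and segments with the intervals that they occupy in $w$.

The own letters of a cell contribute at most $M\delta$, in absolute value, to the $x$-value of any interval. Summing over all cells, we find:

**(d)** The horizontal letters of all columns together contribute at most $u/(10K)$, in absolute value, to the $x$-value of any interval.

### 4.2 Its derivation tree

Assume that $w$ has a derivation tree. We use two kinds of markings. Let $A$ be a column other than $C_0$, or let $A=w_0$. The *segments of $A$* are its vertical segments in the first case, and the segments of the beams in the second. The *$A$-marking* selects the nodes whose interval contains a segment of $A$.

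**Lemma 13.**

1. *Two disjoint subintervals of $A$ that each contain a segment of $A$ have different values.*
2. *The $A$-marking is $t$-bounded.*
3. *Given $2K$ segments of $A$ contained in $Q(\nu)$, the remainder of every respecting reduct of $\nu$ contains one of them.*

*Proof.* (1) Let the right interval contain segment number $j$. The left interval then meets only earlier segments.

If $A$ is a column, the left interval has smaller $|y|$. If $A=w_0$, then by (d) its $x$-value is at most $(2^j-2)u+u/(10K)$, whereas that of the right interval is at least $2^ju-u/(10K)$.

(2) The exits of a node have at most $k$ different labels. By (1) and Lemma 2, at most $k$ marked exits have their interval within $A$. At most two further exits meet $A$.

(3) An unmarked exit meets at most two segments of $A$, and fewer than $K$ exits are retained. ∎

Call a set of positions *balanced* if it is a union of at most $K$ intervals and its $x$-value is at most $K$ in absolute value. By (2), remainders are balanced. A *chain* is a family of balanced sets that is linearly ordered by inclusion.

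**Lemma 14.** *Given at most $m$ chains and a column $C\ne C_0$, some block of $C$ is split by no member of these chains.*

*Proof.* A *border* of a set $R$ is a pair of adjacent positions of which exactly one is in $R$. A balanced set has at most $2K$ borders.

Say that $R$ *isolates* a child $c$ of a cell $e$ if $R$ has a border within $e$, and all its borders within $e$ lie within $c$. A chain isolates $c$ if one of its members does.

We show that every cell $e$ of positive depth has a child that none of the given chains isolates. This suffices. Following such children from $C$ down to a block gives $2K+1$ nested cells. If a member $R$ of a chain split that block, each of these cells would contain between 1 and $2K$ borders of $R$. Two consecutive cells would contain equally many, so $R$ would isolate the smaller one.

Fix $e$, with parameters $\delta,n,W$, and fix one chain. If $R$ isolates $c$, then the part of $e$ to the left of $c$ lies entirely in $R$ or entirely outside it. The same holds for the part to the right. This gives four modes of isolation.

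In mode (out, out), the set $R\cap e$ is nonempty and contained in $c$. As the members of the chain are nested, at most one child is isolated in this mode. By taking complements, the same holds for mode (in, in).

Consider mode (in, out). If $c$ is the $j$-th child of its period, then the own letters of $e$ contribute $j\delta$ to $x(R)$. The own letters of cells replaced after $e$ contribute at most
$$KM\cdot\frac{\delta}{10KM}=\frac{\delta}{10}$$
in absolute value. Moreover, $|x(R)|\le K\le\delta/10$. The remaining $W$ horizontal letters, which we call *old*, must therefore contribute $-j\delta$, up to an error of $\delta/5$.

Now suppose that two children in the same period are isolated in this mode, by $R$ and $R'$. The old letters contribute amounts to $x(R)$ and $x(R')$ that differ by more than $\delta/2$. So the difference of the two sets contains more than $\delta/2$ old letters.

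In this mode the isolating set grows as the child moves to the right. Hence the differences obtained from distinct periods are disjoint, and there are at most $2W/\delta$ such periods. Mode (out, in) is symmetric, with contribution $-j\delta$ from the own letters.

Thus, outside at most $4W/\delta+2$ periods, the chain isolates at most two children per period. By (3), some period is unexceptional for all the given chains. At most $2m$ of its $M=2m+1$ children are isolated. ∎

A node *links* two columns if its interval splits both. Such an interval contains everything between the two columns, but contains neither the first position of the left one nor the last position of the right one.

**Lemma 15.** *Every column $C\neq C_0$ is linked to an older column of the opposite sign.*

*Proof.* Suppose not. Use the $C$-marking, and call a node of the core tree *heavy* if its core contains at least $2K$ segments of $C$. By (b), the heavy nodes form a subtree that contains the root.

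Let $\nu$ be heavy. By Lemma 13(3), the remainder of a respecting reduct of $\nu$ contains a segment of $C$. That segment is longer, by more than $K$, than all vertical segments of younger columns together. By (2), the remainder must meet an older column of the opposite sign. Hence so does $Q(\nu)$.

The cores of two incomparable heavy nodes cannot meet the same such column. Otherwise the node given by (c) would link that column to $C$. The subtree of heavy nodes thus has at most $m$ leaves. Applying Lemma 6 to the paths that lead to these leaves, we obtain at most $m$ chains of remainders.

Now consider any block of $C$. Apply Lemma 5 to its $\beta$ segments, with $\theta=2K$. We get a node whose core contains at least $2K$ of them, and at most $4tK<\beta$. This node is heavy, so it contributes a remainder $R$ to one of the chains.

By Lemma 13(3), $R$ meets the block. It does not contain the block, since it is contained in the core. So every block of $C$ is split, contradicting Lemma 14. ∎

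A *nest* is a family of nodes $\nu_\alpha$, indexed by the binary words $\alpha$ of length at most $k+1$, with the following properties. Each $I(\nu_\alpha)$ lies within $w_0$ and contains a beam. For $|\alpha|\le k$, the intervals $I(\nu_{\alpha0})$ and $I(\nu_{\alpha1})$ are disjoint subsets of $I(\nu_\alpha)$.

**Lemma 16.** *The derivation tree contains a nest.*

*Proof.* We first show that, for each slot of positive depth, two of the columns created by its replacement are linked.

Suppose not. By Lemma 15, each of these columns is linked to a column of the opposite sign that existed before the replacement, and hence lies outside the slot. There are more new columns than earlier ones. So two of the new columns, $C$ and $C''$ from left to right, are linked to the same column $H$.

They have the same sign, so the new column $C'$ that follows $C$ lies strictly between them. It has the other sign, and is linked to some $H'\ne H$ outside the slot.

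Let $J,J',J''$ be the intervals of the three links. By symmetry, assume that $H$ lies to the right of the slot.

- If $H'$ lies to the left of the slot, or to the right of $H$, then $J'$ and $J$ intersect and neither contains the other.
- If $H'$ lies between the slot and $H$, the same holds for $J'$ and $J''$.

Both cases are impossible for intervals of nodes.

So a slot of depth $d>0$ contains the interval of a node, which in turn contains two disjoint slots of depth $d-1$. Start with the slot of depth $k+2$, and repeat this down to the slots of depth 1. The nodes obtained form a nest. ∎

**Lemma 17.** *The derivation tree contains no nest.*

*Proof.* Suppose that it does, and use the $w_0$-marking.

If $I(\nu)$ lies within $w_0$, then $Q(\nu)$ contains fewer than $2K$ segments. Otherwise, by Lemma 13(3), some remainder within $w_0$ would contain a beam segment. By (d), its $x$-value would be at least $2u-u/10>K$, contradicting (2).

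Let $F_0=\{\nu_\lambda\}$, and let $F_{i+1}$ consist of the marked exits of the nodes in $F_i$. The nodes in $F_i$ have a common stack, and their intervals are disjoint and lie within $w_0$. By Lemmas 2 and 13(1), $|F_i|\le k$. Since the height decreases with $i$, the set $F_i$ is eventually empty.

Say that a segment is *covered* at time $i$ if it lies within the interval of a node in $F_i$. A segment covered at time $i$ but not at time $i+1$ either lies in the core of a node in $F_i$, or is split by the interval of a node in $F_{i+1}$. The number of such segments is at most
$$k(2K-1)+2k<\beta.$$

For each $\alpha$ of length $k+1$, choose a beam in $I(\nu_\alpha)$. Consider the first time $i$ at which some segment of a chosen beam is not covered, and let this beam be the one for $\alpha$. By the bound just given, every chosen beam still has a covered segment at time $i$.

For $1\le j\le k+1$, let $\alpha_j$ be the prefix of $\alpha$ of length $j$ with its last letter changed. Choose a node of $F_i$ that covers a segment in $I(\nu_{\alpha_j})$.

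These $k+1$ nodes are distinct. Indeed, suppose that the same node is chosen for $j$ and for some $j'>j$, and let $\alpha'$ be the prefix of $\alpha$ of length $j$. The interval of that node meets the disjoint intervals $I(\nu_{\alpha_j})$ and $I(\nu_{\alpha'})$, and hence contains both. It then covers the whole beam chosen for $\alpha$, which is false.

So $|F_i|\ge k+1$, a contradiction. ∎

Lemmas 16 and 17 together show that $w$ has no derivation. This proves Theorem 12.

**Finale.** It remains to combine Sections 3 and 4.

**Theorem 18.** *Let $G$ be a finitely generated group.*

1. *If the word problem of $G$ is indexed, then every finitely generated amenable subgroup of $G$ is virtually cyclic.*
2. *If $G$ is amenable, then its word problem is indexed iff it is context-free iff $G$ is virtually cyclic.*

*Proof.* (1) By Corollary 11 the subgroup is virtually nilpotent, so it has a torsion-free nilpotent subgroup $H$ of finite index. If $H$ is nontrivial, let $z\ne1$ be central in $H$.

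An element of infinite order modulo $\langle z\rangle$ would generate a copy of $\mathbb Z^2$ together with $z$. This is impossible by Theorem 12. So $H/\langle z\rangle$ is a finitely generated nilpotent torsion group, and hence finite.

(2) This follows from (1), since virtually cyclic groups have a context-free word problem [MuSc83], and context-free languages are indexed. ∎

In particular, the word problem is not indexed for the lamplighter group, for $BS(1,n)$ with $n\ne0$, or for any group of intermediate growth. The same holds for every finitely generated group that contains one of these.

Our method does not reach all groups. The inequality of Theorem 10 is a weak form of the property of rapid decay, which for instance all hyperbolic groups enjoy, so it cannot single out the virtually free groups by itself. We leave open whether an infinite non-amenable torsion group can have an indexed word problem. We also note that Theorem 10 uses the grammar only through Lemma 7. It would be interesting to know whether that lemma holds at the higher levels of the OI hierarchy.
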